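\documentclass[12pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\numberwithin{equation}{section}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{{\partial\mathbb D}}
\newcommand{\Dir}{\mathcal D}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\begin{center}
{\scshape\Large Angular Derivatives, Zero Sets and\\
Cyclic Vectors in the Dirichlet Space\par}
\vspace{0.45cm}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
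\end{center}

\begin{abstract}
We characterize the zero sets and the inner factors of functions in the
Dirichlet space, and in the standard weighted spaces between it and the Hardy
space, by the convergence of an explicit scalar recursion on dyadic arcs. The
same recursion characterizes the cyclic vectors of the Dirichlet space. It
follows that the Brown--Shields conjecture is false: there is an outer
function, smooth on the closed disc, which is not cyclic although its zero set
has logarithmic capacity zero.
\end{abstract}

\section{Introduction}

Write $dA$ and $dm$ for the normalized Lebesgue measures on the unit disc $\D$
and on its boundary $\T$. If $\Theta$ is an inner function with zeros $\{z_j\}$
and singular measure $\sigma$, the modulus of its angular derivative is
\begin{equation}\label{eq:angular}
 |\Theta'(\xi)|=\sum_j\frac{1-|z_j|^2}{|\xi-z_j|^2}
 +2\int_\T\frac{d\sigma(\eta)}{|\xi-\eta|^2}\in[0,\infty],\qquad \xi\in\T.
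\end{equation}
Lorenzo \cite{Lorenzo} recently showed that the sets on which
\eqref{eq:angular} can be finite are exactly the $F_\sigma$ sets. This paper
deals with a classical question about the size of the same function.

For $0\le\alpha<1$, let $\Dir_\alpha\subset H^2$ be the space of analytic
functions in $\D$ with
\[
 D_\alpha(f)=\int_\D|f'(z)|^2(1-|z|^2)^\alpha\,dA(z)<\infty,
\]
normed by $\|f\|_\alpha^2=|f(0)|^2+D_\alpha(f)$. The \emph{Dirichlet space} is
$\Dir=\Dir_0$. By a formula of Carleson \cite{Carleson60}, $\Theta$ divides a
nonzero function in $\Dir$ exactly when $\int_\T|\Theta'||g|^2\,dm<\infty$ for
some nonzero $g\in\Dir$. The problem is to decide this from $\{z_j\}$ and
$\sigma$. For Blaschke products it is the problem of describing the zero sets
of $\Dir$, which goes back to Carleson \cite{Carleson52}. Shapiro and Shields
\cite{SS} proved that $\sum_j1/\log\frac{e}{1-|z_j|}<\infty$ is sufficient, and
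Nagel, Rudin and Shapiro \cite{NRS} proved that no weaker condition on the
moduli is. Conditions involving the arguments appear in
\cite{Bogdan,KM,PP,RRS}; see also \cite[Chapter~4]{Primer}. To our knowledge,
no explicit condition that is both necessary and sufficient has been given.

Our condition is stated in terms of the dyadic arcs
$I=\{e^{2\pi it}:j2^{-k}\le t<(j+1)2^{-k}\}$, $0\le j<2^k$. We call $k\ge0$ the
generation of $I$, write $|I|=2^{-k}$, denote the two halves of $I$ by $I_-$
and $I_+$, and put
\[
 Q(I)=\{r\xi:\xi\in I,\ 1-|I|\le r<1\},\qquad
 T(I)=Q(I)\setminus\bigl(Q(I_-)\cup Q(I_+)\bigr).
\]
The sets $T(I)$ form a partition of $\D$. Let
\[
 \Phi_\alpha(x)=\tfrac12\log\bigl(1+2^{1-\alpha}(e^x-1)\bigr),\qquad x\ge0.
\]
By \emph{data} we mean a family $n=(n_I)$ of nonnegative numbers together with
a finite positive measure $\sigma$ on $\T$. Given $k\ge0$, set
$x_I^{(k)}=\sigma(I)/|I|$ on the arcs of generation $k$, and on larger arcs set
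\begin{equation}\label{eq:recursion}
 x_I^{(k)}=n_I+\Phi_\alpha\bigl(x_{I_-}^{(k)}\bigr)
 +\Phi_\alpha\bigl(x_{I_+}^{(k)}\bigr).
\end{equation}
These numbers increase with $k$, and we define
\[
 \kappa_\alpha(n,\sigma)=\lim_{k\to\infty}x_\T^{(k)}\in[0,\infty],
 \qquad \kappa_\alpha(n)=\kappa_\alpha(n,0).
\]
For a sequence $Z\subset\D$, the symbol $\kappa_\alpha(Z)$ refers to
$n_I=\#(Z\cap T(I))$, counting multiplicities; it is infinite if some $n_I$ is.
For an inner function, $\kappa_\alpha(\Theta)$ refers to the data given in this
way by its zeros and by its singular measure.

\begin{maintheorem}\label{thm:zeros}
Let $0\le\alpha<1$ and let $\Theta$ be an inner function.
\begin{enumerate}
\item[(a)] $\Theta$ divides a nonzero function in $\Dir_\alpha$ if and only if
$\kappa_\alpha(\Theta)<\infty$, and then $\Theta$ is the inner factor of a
bounded function in $\Dir_\alpha$. In particular, $Z\subset\D$ is a zero set of
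$\Dir_\alpha$ if and only if $\kappa_\alpha(Z)<\infty$.
\item[(b)] If $\Theta$ has no zeros in $\{|z|<1/2\}$, then, with constants
depending only on $\alpha$,
\[
 \log\inf\bigl\{\|f\|_\alpha^2: f\in\Dir_\alpha\cap\Theta H^2,\ f(0)=1\bigr\}
 \asymp\kappa_\alpha(\Theta).
\]
\end{enumerate}
\end{maintheorem}

For the Dirichlet space, the substitution $R=e^x$ turns \eqref{eq:recursion}
into
\begin{equation}\label{eq:R}
 R_I=e^{n_I}\sqrt{(2R_{I_-}-1)(2R_{I_+}-1)}.
\end{equation}
Thus one starts from $R=1$ in a remote generation, and $Z$ is a zero set
exactly when $R_\T$ stays bounded. The limiting case $\alpha=1$ reads
$R_I=e^{n_I}\sqrt{R_{I_-}R_{I_+}}$ and gives the Blaschke condition. Part~(b)
also yields a description of all onto interpolating sequences of $\Dir$
(Corollary~\ref{cor:interpolation}).

A closely related problem concerns cyclic vectors. Let $[f]$ be the closure in
$\Dir_\alpha$ of the polynomial multiples of $f$. The function $f$ is
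\emph{cyclic} if $1\in[f]$. Brown and Shields \cite{BS} proved that a cyclic
function in $\Dir$ is outer and that its boundary zero set has logarithmic
capacity zero. The converse is known as the Brown--Shields conjecture. For
functions continuous on $\overline\D$, it was proved by Hedenmalm and Shields
\cite{HS} when the zero set is countable, and by El-Fallah, Kellay and Ransford
\cite{EKR06,EKR09} for several classes of uncountable sets; see also
\cite[Chapter~9]{Primer}.

For a closed set $E\subset\T$, let $n_I^{E,k}=1$ if $I\cap E\ne\varnothing$ and
$|I|\le2^{-k}$, and let $n_I^{E,k}=0$ otherwise. The quantity that takes the
place of capacity is the decreasing limit
\[
 \kappa_\alpha^*(E)=\lim_{k\to\infty}\kappa_\alpha(n^{E,k}).
\]

\begin{maintheorem}\label{thm:cyclic}
\leavevmode\par
\begin{enumerate}
\item[(a)] Let $f\in\Dir$ be outer, let $f_1$ be the outer function with
boundary modulus $\min\{1,|f|\}$, and put
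$b_I=\min\{1,\int_{T(I)}|f_1'/f_1|^2\,dA\}$. Then $f$ is cyclic in $\Dir$ if
and only if $\kappa_0(\varepsilon b)\to0$ as $\varepsilon\to0^+$.
\item[(b)] Let $f$ be outer with $f'\in H^2$, and let
$E=\{\xi\in\T:f(\xi)=0\}$. Then, for $0\le\alpha<1$, $f$ is cyclic in
$\Dir_\alpha$ if and only if $\kappa_\alpha^*(E)=0$.
\end{enumerate}
\end{maintheorem}

These conditions are strictly stronger than the conjectured one, and no
condition on the Hausdorff measure of the zero set can replace them.

\begin{maintheorem}\label{thm:BS}
Let $h:[0,\infty)\to[0,\infty)$ be continuous and increasing, with $h(0)=0$.
There is an outer function $f\in C^\infty(\overline\D)$ whose zero set has
logarithmic capacity zero and Hausdorff $h$-measure zero, and which is not
cyclic in any $\Dir_\alpha$, $0\le\alpha<1$. In particular, the Brown--Shields
conjecture is false.
\end{maintheorem}

The reason can be seen in \eqref{eq:R} with $n_I=0$. If the two halves of $I$
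carry the same value, the recursion is $R\mapsto2R-1$. If one half is empty, it
is $R\mapsto\sqrt{2R-1}$. Hence $2^s$ steps of the first kind make up for $s$
steps of the second. Capacity allows no such compensation, since a subset of an
arc never has more capacity than the arc.

Both directions of our criteria come from dyadic estimates. Carleson's formula
controls the differences between the arithmetic and geometric means of $|f|^2$
on dyadic arcs, and the inequality between these means leads to
\eqref{eq:recursion}. Conversely, a solution of the recursion supplies the
coefficients of an outer function. Dyadic trees are an established model for
the Dirichlet space, notably through the work of Arcozzi, Rochberg and Sawyer
\cite{ARS}, and \eqref{eq:recursion} is a relative of the series and parallel
laws that compute capacity on a tree \cite{LP}. Exponentials of sums of Cauchy
kernels are a classical way of producing boundary zeros, as in \cite{TW}. The
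use of small powers of an outer function comes from Richter and Sundberg
\cite{RS92}.

Section~2 contains the results we quote and the basic properties of the
recursion. The upper estimate for $\kappa_\alpha$ is proved in Section~3, and
the outer function is constructed in Section~4. Theorem~\ref{thm:zeros} and its
consequences occupy Section~5, and Theorems~\ref{thm:cyclic} and~\ref{thm:BS}
are proved in Section~6.

\section{Preliminaries}

We fix $0\le\alpha<1$ and write $\Phi=\Phi_\alpha$. The letters $I,J$ always
denote dyadic arcs, and $J\subset I$ allows equality. The constants $C$, and
those implicit in $\lesssim$ and $\asymp$, depend only on $\alpha$ unless
stated otherwise.

\begin{theoremA}[Carleson \cite{Carleson60}]\label{thm:Carleson}
Let $0\ne f\in H^2$ have inner factor $\Theta$, and let $p=|f|^2$ on $\T$. Then
\[
 D_0(f)=\int_\T|\Theta'|\,p\,dm+\frac12\int_\T\int_\T
 \frac{(p(\xi)-p(\eta))(\log p(\xi)-\log p(\eta))}{|\xi-\eta|^2}
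 \,dm(\xi)\,dm(\eta).
\]
\end{theoremA}

The next two results are needed only for the sufficiency parts of
Theorem~\ref{thm:cyclic}.

\begin{theoremA}[Richter--Sundberg \cite{RS91,RS92}]\label{thm:RS}
Let $u,f\in\Dir$. If $|u|\le|f|$ in $\D$, then $[u]\subset[f]$. If $u$ is
outer, $t>0$ and $u^t\in\Dir$, then $[u^t]=[u]$.
\end{theoremA}

\begin{theoremA}[Korenblum \cite{Korenblum}]\label{thm:Korenblum}
Let $f$ be outer, let $f',g'\in H^2$, and suppose that $g$ vanishes at every
zero of $f$ on $\T$. Then $g$ is a limit of polynomial multiples of $f$ in the
norm $|u(0)|+\|u'\|_{H^2}$.
\end{theoremA}

A closed set $E\subset\T$ is a \emph{Carleson set} if
$\log\dist(\cdot,E)\in L^1(\T)$.

\begin{theoremA}[Taylor--Williams \cite{TW}]\label{thm:TW}
Every Carleson set is the zero set of an outer function in
$C^\infty(\overline\D)$.
\end{theoremA}

We turn to the recursion.

\begin{lemma}\label{lem:Phi}
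The function $\Phi$ is increasing and concave, and
$0\le\Phi(x)\le2^{-\alpha}x$. There is $c_0=c_0(\alpha)>0$ such that, for
$x\ge0$, $a=\min\{1,x\}$ and $L\ge1$,
\begin{align}
 \Phi(x)&\ge x/2+c_0a,\label{eq:Phi1}\\
 \Phi(x)&\ge2^{-\alpha}e^{-a}x+c_0a^2,\label{eq:Phi2}\\
 \Phi(Lx)&\le L\Phi(x)-c_0(L-1)a^2.\label{eq:Phi3}
\end{align}
\end{lemma}

\begin{proof}
Put $\beta=2^{1-\alpha}-1\in(0,1]$. Then
\begin{equation}\label{eq:Phiform}
 \Phi(x)=\frac x2+\frac12\log\bigl(1+\beta(1-e^{-x})\bigr),\qquad
 \Phi'(x)=\frac{2^{-\alpha}}{1+\beta(1-e^{-x})}.
\end{equation}
Since $a/2\le1-e^{-x}\le a$, this gives the first assertions, \eqref{eq:Phi1},
and $\Phi'(x)\ge2^{-\alpha}e^{-a}$. As $\Phi''$ is continuous and negative on
$[0,\infty)$,
\[
 \Phi(x)-x\Phi'(x)=-\int_0^xt\,\Phi''(t)\,dt\ge c_0a^2
\]
if $c_0$ is small enough. This proves \eqref{eq:Phi2}. It also proves
\eqref{eq:Phi3}, because $\Phi(Lx)\le\Phi(x)+(L-1)x\Phi'(x)$ by concavity.
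\end{proof}

\begin{lemma}\label{lem:comparison}
Let $(n,\sigma)$ be data.
\begin{enumerate}
\item[(a)] If $\kappa_\alpha(n,\sigma)<\infty$, the limits
$x_I=\lim_kx_I^{(k)}$ are finite and satisfy
\begin{equation}\label{eq:solution}
 x_I=n_I+\Phi(x_{I_-})+\Phi(x_{I_+}),\qquad x_I\ge\sigma(I)/|I|.
\end{equation}
\item[(b)] If $y_I\ge n_I+\Phi(y_{I_-})+\Phi(y_{I_+})$ and
$y_I\ge\sigma(I)/|I|$ for all $I$, then $\kappa_\alpha(n,\sigma)\le y_\T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\Phi(x)\ge x/2$, we have $x_I^{(k+1)}\ge\sigma(I)/|I|=x_I^{(k)}$ in
generation $k$. As $\Phi$ is increasing, the inequality
$x_I^{(k+1)}\ge x_I^{(k)}$ passes to all larger arcs. Also
$x_I^{(k)}\le x_\T^{(k)}/|I|$, so (a) follows by letting $k\to\infty$. In (b),
induction from generation $k$ to generation $0$ gives $x_I^{(k)}\le y_I$.
\end{proof}

\section{Dyadic estimates and angular derivatives}

In this section $0\ne f\in\Dir_\alpha$, $p=|f|^2$ on $\T$, and $\Theta$ is an
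inner divisor of $f$, possibly constant, with zeros $\{z_j\}$ and data
$(n,\sigma)$. Put $\mu(I)=\sigma(I)+\sum_{J\subset I}n_J|J|$ and
\[
 A_I=A_I(f)=\frac1{|I|}\int_Ip\,dm,\qquad
 G_I^0=\exp\Bigl(\frac1{|I|}\int_I\log p\,dm\Bigr),\qquad
 G_I=G_I^0e^{-\mu(I)/|I|}.
\]
Then $0<G_I\le G_I^0\le A_I$, and
\begin{equation}\label{eq:means}
 A_I=\tfrac12(A_{I_-}+A_{I_+}),\qquad \sqrt{G_{I_-}G_{I_+}}=e^{n_I}G_I.
\end{equation}
Since $|J|/2<1-|z|\le|J|$ on $T(J)$, the measure
$\nu_\Theta=\sigma+\sum_j(1-|z_j|)\delta_{z_j}$ satisfies
\begin{equation}\label{eq:munu}
 \nu_\Theta(Q(I)\cup I)\le\mu(I)\le2\nu_\Theta(Q(I)\cup I).
\end{equation}
In particular $|\Theta(0)|^2\le e^{-\mu(\T)}$, and therefore
$G_\T\ge|f(0)|^2$.

\begin{lemma}\label{lem:means}
We have $\sum_I|I|^\alpha(A_I-G_I)\lesssim D_\alpha(f)$.
\end{lemma}

\begin{proof}
We begin with two observations. First,
\begin{equation}\label{eq:split}
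 A_I-G_I\le(A_I-G_I^0)+A_I\min\{1,\mu(I)/|I|\}.
\end{equation}
Second, the function $\psi(s,t)=s\log(s/t)-s+t$ is nonnegative for $s,t>0$, so
for every $s>0$,
\begin{equation}\label{eq:psi}
 \frac1{|I|}\int_I\psi(s,p)\,dm=\psi(s,G_I^0)+A_I-G_I^0\ge A_I-G_I^0.
\end{equation}

\medskip\noindent\textbf{The case $\alpha=0$.}
Take $s=p(\xi)$ in \eqref{eq:psi} and average over $\xi\in I$. As
$\psi(s,t)+\psi(t,s)=(s-t)\log(s/t)$, we obtain
\[
 A_I-G_I^0\le\frac1{2|I|^2}\int_I\int_I
 (p(\xi)-p(\eta))\log\frac{p(\xi)}{p(\eta)}\,dm(\xi)\,dm(\eta).
\]
For $\xi\in\T$ and $w\in\overline\D$, the sum of $|I|^{-2}$ over the arcs with
$\xi\in I$ and $w\in Q(I)\cup I$ is at most $C|\xi-w|^{-2}$. With $w=\eta$,
this bounds $\sum_I(A_I-G_I^0)$ by a constant multiple of the double integral
in Theorem~\ref{thm:Carleson}. Together with \eqref{eq:munu} and
\eqref{eq:angular}, it also gives
\[
 \sum_IA_I\frac{\mu(I)}{|I|}
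 =\int_\T p(\xi)\sum_{I\ni\xi}\frac{\mu(I)}{|I|^2}\,dm(\xi)
 \lesssim\int_\T|\Theta'|\,p\,dm.
\]
The last integral can only increase if $\Theta$ is replaced by the full inner
factor of $f$. The claim follows from \eqref{eq:split} and
Theorem~\ref{thm:Carleson}.

\medskip\noindent\textbf{The case $0<\alpha<1$.}
Let $P[\,\cdot\,]$ denote the Poisson integral. The mean of $P[p]-|f|^2$ on the
circle of radius $r$ is $\sum_k|\hat f(k)|^2(1-r^{2k})$. Hence
\begin{equation}\label{eq:Garsia}
 \int_\D\bigl(P[p]-|f|^2\bigr)(1-|z|)^{\alpha-2}\,dA
 \asymp\sum_{k\ge1}k^{1-\alpha}|\hat f(k)|^2\asymp D_\alpha(f).
\end{equation}
Fix $z\in T(I)$ and put $\gamma=\exp P[\log p](z)$, so that
$\gamma\le P[p](z)$ and $|f(z)|^2\le\gamma|\Theta(z)|^2$. The Poisson kernel of
$z$ is $\gtrsim1/|I|$ on $I$. Thus \eqref{eq:psi} gives
\[
 P[p](z)-|f(z)|^2\ge P[p](z)-\gamma=P[\psi(\gamma,p)](z)\gtrsim A_I-G_I^0.
\]
Moreover,
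\[
 -\log|\Theta(z)|^2\ge\int\frac{1-|z|^2}{|1-\overline wz|^2}\,d\nu_\Theta(w)
 \gtrsim\frac{\mu(I)}{|I|},
\]
and therefore
\[
 P[p](z)-|f(z)|^2\ge P[p](z)\bigl(1-|\Theta(z)|^2\bigr)
 \gtrsim A_I\min\{1,\mu(I)/|I|\}.
\]
By \eqref{eq:split}, $A_I-G_I\lesssim P[p]-|f|^2$ on $T(I)$. Since
$\int_{T(I)}(1-|z|)^{\alpha-2}dA\asymp|I|^\alpha$, the claim follows from
\eqref{eq:Garsia}.
\end{proof}

In the next estimate the numbers $v_I$ allow arcs on which $f$ is small to be
counted as additional zeros. They will be needed for cyclic vectors.

\begin{proposition}\label{prop:upper}
Suppose that $0\le v_I\le1$ and $V=\sum_Iv_I|I|^\alpha A_I(f)<\infty$. Then
$\kappa_\alpha(n+v,\sigma)<\infty$. If $f(0)\ne0$, then
\[
 \kappa_\alpha(n+v,\sigma)\lesssim
 \log\Bigl(1+\frac{D_\alpha(f)+V}{|f(0)|^2}\Bigr).
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:means}, the numbers
\[
 R_I=1+\frac1{|I|^\alpha G_I}\sum_{J\subset I}|J|^\alpha(A_J-G_J+v_JG_J),
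 \qquad y_I=\log R_I,
\]
are finite. The term $J=I$ shows that $R_I\ge A_I/G_I$, so
$y_I\ge\sigma(I)/|I|$. Put $s_I=\Phi(y_{I_-})+\Phi(y_{I_+})$. Using
\eqref{eq:means}, $A_{I_\pm}\ge G_{I_\pm}$, and the inequality between the
arithmetic and geometric means, we get
\begin{align*}
 G_I(R_I-v_I)&=A_I+2^{-\alpha}\sum_\pm G_{I_\pm}(R_{I_\pm}-1)\\
 &\ge\frac12\sum_\pm G_{I_\pm}\bigl(1+2^{1-\alpha}(R_{I_\pm}-1)\bigr)
 \ge\sqrt{G_{I_-}G_{I_+}}\,e^{s_I}=G_Ie^{n_I+s_I}.
\end{align*}
That is,
\begin{equation}\label{eq:y}
 y_I-s_I\ge\log\bigl(e^{n_I}+v_Ie^{-s_I}\bigr).
\end{equation}
Let $L=8+4/c_0$. By \eqref{eq:Phi3},
\[
 Ly_I-\sum_\pm\Phi(Ly_{I_\pm})
 \ge L(y_I-s_I)+c_0(L-1)\sum_\pm\min\{1,y_{I_\pm}\}^2.
\]
We claim that the right-hand side is at least $n_I+v_I$. If $s_I\le1$, then
\eqref{eq:y} gives $y_I-s_I\ge\max\{n_I,v_I/4\}$, and the first term suffices.
If $s_I>1$, then one of $y_{I_\pm}$ exceeds $1/2$, because $\Phi(x)\le x$. The
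second term is then at least $1$, while the first is at least $n_I$. This
proves the claim.

Lemma~\ref{lem:comparison}(b), applied to $(Ly_I)$, now yields
\[
 \kappa_\alpha(n+v,\sigma)\le Ly_\T
 \le L\log\Bigl(1+\frac{CD_\alpha(f)+V}{G_\T}\Bigr).
\]
Finally, $G_\T>0$, $G_\T\ge|f(0)|^2$, and $\log(1+Ct)\le C\log(1+t)$ for
$C\ge1$.
\end{proof}

\section{The dyadic construction}

In this section $(n,\sigma)$ are data with
$\kappa=\kappa_\alpha(n,\sigma)<\infty$, and $(x_I)$ is given by
Lemma~\ref{lem:comparison}(a), so that $x_\T=\kappa$. Put
\[
 a_I=\min\{1,x_I\},\qquad q_I=\exp\Bigl(-\sum_{J\supset I}a_J\Bigr).
\]

\begin{lemma}\label{lem:weights}
The following estimates hold:
\begin{align}
 \sigma(I)+\sum_{J\subset I}|J|(n_J+a_J)&\lesssim|I|x_I,\label{eq:mass}\\
 \sum_I|I|^\alpha q_I(n_I+a_I^2)&\lesssim\kappa,\label{eq:energy}\\
 q_Ix_I&\le(1+\kappa)a_I.\label{eq:size}
\end{align}
\end{lemma}

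\begin{proof}
By \eqref{eq:solution} and \eqref{eq:Phi1},
\[
 |I|x_I\ge|I|n_I+\sum_{J=I_\pm}\bigl(|J|x_J+2c_0|J|a_J\bigr).
\]
Iterating, and using $a_I\le x_I$ and $\sigma(I)\le|I|x_I$, we obtain
\eqref{eq:mass}.

Put $w_I=|I|^\alpha q_I$. If $J$ is a half of $I$, then
$w_J=2^{-\alpha}e^{-a_J}w_I\le w_I$. Thus \eqref{eq:solution} and
\eqref{eq:Phi2} give
\[
 w_Ix_I\ge w_In_I+\sum_{J=I_\pm}\bigl(w_Jx_J+c_0w_Ja_J^2\bigr).
\]
Iterating from $I=\T$, and using $w_\T\le1$ and $a_\T^2\le\kappa$, we obtain
\eqref{eq:energy}.

Since $x_I=a_I\max\{1,x_I\}$, for \eqref{eq:size} it is enough to show that
$q_I\max\{1,x_I\}\le1+\kappa$. This is clear for $\T$, and for any arc $J$ with
$x_J\le1$. If $J$ is a half of $I$ and $x_J>1$, then $q_J=q_I/e$ and
$x_J\le2x_I$, so $q_Jx_J\le q_Ix_I$. The bound follows by induction on the
generation.
\end{proof}

Call two arcs of the same generation \emph{neighbours} if they are equal or
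adjacent. Let $\mathcal N(I)$ be the family of all neighbours of the dyadic
arcs that contain $I$. It has at most three members in each generation.

\begin{proposition}\label{prop:construction}
There is an outer function $g$ with $|g|\le1$ and $e^{-C\kappa}\le g(0)\le1$
that has the following properties.
\begin{enumerate}
\item[(a)] $|g|\le q_I^2$ on $Q(I)$, for every $I$.
\item[(b)] Let $\Theta$ be an inner function, possibly constant, with at most
$n_I$ zeros in each $T(I)$ and with singular measure at most $\sigma$. Then
\begin{equation}\label{eq:pointwise}
 |(\Theta g)'(z)|\lesssim(1+\kappa)\sum_{J\in\mathcal N(I)}\frac{q_Ja_J}{|J|},
 \qquad z\in T(I),
\end{equation}
and $D_\alpha(\Theta g)\lesssim\kappa(1+\kappa)^2$.
\end{enumerate}
In particular, $\|g-1\|_\alpha^2\lesssim\kappa$ if $\kappa\le1$.
\end{proposition}

\begin{proof}
Let $z_I=(1-|I|)c_I\in T(I)$, where $c_I$ is the centre of $I$, and define
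\[
 H(z)=\sum_I\frac{a_I|I|}{1-\overline{z_I}z},\qquad g=e^{-MH},
\]
where $M$ is a large absolute constant. By \eqref{eq:mass},
$H(0)=\sum_Ia_I|I|\lesssim\kappa$, and the series converges locally uniformly.
Each term is bounded and has nonnegative real part. By monotone convergence,
$\re H$ is the Poisson integral of a nonnegative integrable function. Hence $g$
is outer, $|g|\le1$ and $e^{-C\kappa}\le g(0)\le1$.

Let $Q^*(J)$ be the union of the boxes $Q(J')$ over the neighbours $J'$ of $J$.
For $z\in Q^*(J)$ we have $\re(1-\overline{z_J}z)\ge|J|$ and
$|1-\overline{z_J}z|\lesssim|J|$, so the term of $H$ indexed by $J$ has real
part $\gtrsim a_J$. The sets $Q^*(J)$ increase with $J$. We can therefore fix
$M$ so that
\begin{equation}\label{eq:gsmall}
 |g|\le q_J^2\quad\text{on }Q^*(J),\text{ for every }J.
\end{equation}
This contains (a).

To prove (b), let $\nu=\nu_\Theta+\sum_Ia_I|I|\delta_{z_I}$. Differentiating
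the factors of $\Theta g$ one at a time gives
\[
 |(\Theta g)'(z)|\lesssim|g(z)|\int\frac{d\nu(w)}{|1-\overline wz|^2},
\]
and $\nu(Q(J)\cup J)\lesssim|J|x_J$ by \eqref{eq:mass}. Let $z\in T(I)$, where
$I$ has generation $k$. For $0\le j\le k$, let $\Omega_j$ be the union of the
sets $Q(J)\cup J$ over the arcs $J\in\mathcal N(I)$ of generation $j$. Then
$\Omega_0=\overline\D$. If $j<k$ and $w\notin\Omega_{j+1}$, then either
$1-|w|>2^{-j-1}$ or $\dist(w/|w|,I)\gtrsim2^{-j}$. In both cases
$|1-\overline wz|\gtrsim2^{-j}$. For $w\in\Omega_k$ we use
$|1-\overline wz|\ge2^{-k-1}$. Consequently
\[
 \int\frac{d\nu(w)}{|1-\overline wz|^2}\lesssim\sum_{j=0}^k4^j\nu(\Omega_j)
 \lesssim\sum_{J\in\mathcal N(I)}\frac{x_J}{|J|}.
\]
Since $z\in Q^*(J)$ for every $J\in\mathcal N(I)$, \eqref{eq:gsmall} and
\eqref{eq:size} give \eqref{eq:pointwise}.

Integrating \eqref{eq:pointwise} and applying the Cauchy--Schwarz inequality,
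\[
 \frac{D_\alpha(\Theta g)}{(1+\kappa)^2}
 \lesssim\sum_I|I|^\alpha
 \Bigl(\sum_{J\in\mathcal N(I)}\frac{|I|}{|J|}q_Ja_J\Bigr)^2
 \lesssim\sum_I|I|^\alpha\sum_{J\in\mathcal N(I)}
 \Bigl(\frac{|I|}{|J|}\Bigr)^{3/2}q_J^2a_J^2.
\]
Given $J$ and $j\ge0$, at most $3\cdot2^j$ arcs $I$ satisfy
$J\in\mathcal N(I)$ and $|I|=2^{-j}|J|$. The last sum is therefore
$\lesssim\sum_J|J|^\alpha q_J^2a_J^2$, which is $\lesssim\kappa$ by
\eqref{eq:energy}. The final assertion follows by taking $\Theta=1$.
\end{proof}

\section{Zero sets}

\begin{proof}[Proof of Theorem~\ref{thm:zeros}]
Write $\kappa=\kappa_\alpha(\Theta)$.

\medskip\noindent\textbf{Necessity.}
If $\Theta$ divides a nonzero $f\in\Dir_\alpha$, then
Proposition~\ref{prop:upper} with $v=0$ gives $\kappa<\infty$. If $f(0)=1$, it
gives $\kappa\lesssim\log\|f\|_\alpha^2$.

\medskip\noindent\textbf{Sufficiency.}
If $\kappa<\infty$, Proposition~\ref{prop:construction} provides a bounded
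outer function $g$ with $\Theta g\in\Dir_\alpha$. A sequence with
$\kappa_\alpha(Z)<\infty$ satisfies the Blaschke condition by \eqref{eq:mass},
so the statement about zero sets follows. Suppose now that $\Theta$ has no
zeros in $\{|z|<1/2\}$. Then $-\log|\Theta(0)|\lesssim\kappa$, again by
\eqref{eq:mass}. Hence $f=\Theta g/(\Theta(0)g(0))$ satisfies
$\|f\|_\alpha^2\le1+C\kappa(1+\kappa)^2e^{C\kappa}$, and so
$\log\|f\|_\alpha^2\lesssim\kappa$.
\end{proof}

\subsection{The classical sufficient conditions}

The two familiar kinds of zero sets come from the two ends of the graph of
$\Phi$. Since $\Phi$ is concave and vanishes at $0$, it is subadditive, and
therefore $\kappa_\alpha(Z)\le\sum_{z\in Z}\kappa_\alpha(\{z\})$. If
$z\in T(I)$ and $I$ has generation $k$, then $\kappa_\alpha(\{z\})$ is the
$k$th iterate of $\Phi$ at $1$. This is at most $2^{-\alpha k}$. For $\alpha=0$
it is $\lesssim1/(k+1)$, because $\Phi_0(x)\le x-cx^2$ on $[0,1]$ for some
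$c>0$. We recover the conditions of Shapiro and Shields.

On the other hand, $\Phi(0)=0$ and $\Phi(x)\le(x+1)/2$ by \eqref{eq:Phiform}.
In the notation of Section~3, this gives
\[
 \kappa_\alpha(\Theta)\le\mu(\T)+\sum_{I:\,\mu(I)>0}|I|.
\]
The last sum converges if the support of $\sigma$ and the radial projections of
the zeros lie in a Carleson set. So we also recover the known fact that the
Blaschke condition suffices in that case.

\subsection{Onto interpolating sequences}

Let $K(z)=\log\frac e{1-|z|^2}$. An infinite sequence $Z=\{z_j\}$ of distinct
points of $\D$ is \emph{onto interpolating} for $\Dir$ if, whenever
$\sum_j|w_j|^2/K(z_j)<\infty$, some $f\in\Dir$ satisfies $f(z_j)=w_j$ for all
$j$. By a theorem of Bishop \cite{Bishop}, extended to all complete Pick spaces
by Chalmoukis, Dayan and Hartz \cite{CDH}, this holds if and only if there are
$f_j\in\Dir$ with
\begin{equation}\label{eq:minimal}
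 f_j(z_i)=\delta_{ij},\qquad \sup_jK(z_j)\|f_j\|_0^2<\infty.
\end{equation}
Chalmoukis \cite{Chalmoukis} described these sequences by condenser capacities
under the assumption $\sum_j1/K(z_j)<\infty$. The following description needs
no such assumption. Put $\varphi_j(z)=(z_j-z)/(1-\overline{z_j}z)$ and
$Z_j=\{\varphi_j(z_i):i\ne j\}$.

\begin{corollary}\label{cor:interpolation}
$Z$ is onto interpolating for $\Dir$ if and only if
$\sup_jK(z_j)\kappa_0(Z_j)<\infty$.
\end{corollary}

\begin{proof}
Recall that $D_0$ is M\"obius invariant. If \eqref{eq:minimal} holds,
Proposition~\ref{prop:upper} applied to $f_j\circ\varphi_j$ gives
$\kappa_0(Z_j)\lesssim D_0(f_j)$, which proves necessity.

Conversely, suppose that the supremum is finite. Then $Z$ is a Blaschke
sequence, so $K(z_j)\to\infty$. For all large $j$ we thus have
$\kappa_0(Z_j)<1$, and in particular $Z_j$ does not meet $\{|z|<1/2\}$. For
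these $j$, Theorem~\ref{thm:zeros}(b) gives $u_j$ vanishing on $Z_j$, with
$u_j(0)=1$ and $D_0(u_j)\lesssim\kappa_0(Z_j)$. Put $f_j=u_j\circ\varphi_j$.
For $j\ne1$ we have $f_j(z_1)=0$, whence $|f_j(0)|^2\le K(z_1)D_0(f_j)$. This
gives \eqref{eq:minimal} for all large $j$. Theorem~\ref{thm:zeros}(a) supplies
the finitely many remaining functions.
\end{proof}

\section{Cyclic vectors}

\subsection{The general criterion}

\begin{proof}[Proof of Theorem~\ref{thm:cyclic}(a)]
Normalize all outer functions to be positive at $0$, and let $f_k$ be the outer
function with boundary modulus $\min\{k,|f|\}$. Theorem~\ref{thm:Carleson}
gives $D_0(f_k)\le D_0(f)$, and $f_k\to f$ pointwise, hence weakly in $\Dir$.
Since $|f_1|\le|f|$ and $|f_k|\le k|f_1|$, Theorem~\ref{thm:RS} shows that
$[f]=[f_1]$. We may therefore assume that $f=f_1$, so $|f|\le1$.

\medskip\noindent\textbf{Necessity.}
We first show that $\sum_Ib_IA_I(f)<\infty$. Let $w_I$ be a point where $|f|$
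attains its minimum on $\overline{T(I)}$. Then
$b_I|f(w_I)|^2\le\int_{T(I)}|f'|^2dA$, and hence
\[
 \sum_Ib_IA_I(f)\le2D_0(f)
 +2\int_\T\sum_{I\ni\xi}\frac{|f(\xi)-f(w_I)|^2}{|I|}\,dm(\xi).
\]
Put $F_\xi(z)=(f(z)-f(\xi))/(z-\xi)$. The inner sum is
$\lesssim\sum_{I\ni\xi}|I||F_\xi(w_I)|^2$. This is
$\lesssim\|F_\xi\|_{H^2}^2$, since $\sum_{I\ni\xi}|I|\delta_{w_I}$ is a
Carleson measure with an absolute constant. Parseval's identity gives
$\int_\T\|F_\xi\|_{H^2}^2dm(\xi)=D_0(f)$, and the series converges.

If $u$ is a polynomial multiple of $f$, it follows that
$\sum_Ib_IA_I(u)<\infty$. When $u(0)\ne0$, Proposition~\ref{prop:upper} applied
to $u$, with $\Theta=1$ and $v=\varepsilon b$, gives
\[
 \limsup_{\varepsilon\to0}\kappa_0(\varepsilon b)\lesssim D_0(u)/|u(0)|^2.
\]
If $f$ is cyclic, we can let $u\to1$ in $\Dir$, and the right-hand side tends
to zero.

\medskip\noindent\textbf{Sufficiency.}
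Fix $\varepsilon>0$ with $\kappa_0(\varepsilon b)\le1$, and let $g$ be given by
Proposition~\ref{prop:construction} for the data $(\varepsilon b,0)$. Since
$\|g-1\|_0^2\lesssim\kappa_0(\varepsilon b)$, it is enough to prove that
$g\in[f]$. Part~(a) of that proposition and \eqref{eq:energy} give
\begin{equation}\label{eq:dominant}
 \sum_Ib_I\sup_{T(I)}|g|^2<\infty.
\end{equation}
For $0<t\le1$ we have $|f^t|\le1$. Thus $|(f^t)'|\le t|f'/f|$, and
$|(f^t)'(z)|\le(1-|z|^2)^{-1}$ by the Schwarz--Pick lemma. So
$\int_{T(I)}|(f^t)'|^2dA$ is at most $Cb_I$, and it tends to zero with $t$ for
each $I$. In the identity
\[
 (gf^t-g)'=g'(f^t-1)+g\,(f^t)',
\]
both terms therefore belong to $L^2(dA)$ and tend to zero there as $t\to0$, by
dominated convergence and \eqref{eq:dominant}. Hence the bounded outer
functions $u_k=gf^{1/k}$ belong to $\Dir$ and converge to $g$. Now
$u_k^k=g^kf\in\Dir$ and $|u_k^k|\le|f|$. By Theorem~\ref{thm:RS},
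$[u_k]=[u_k^k]\subset[f]$, and so $g\in[f]$.
\end{proof}

\subsection{Smooth functions}

\begin{proof}[Proof of Theorem~\ref{thm:cyclic}(b)]
\textbf{Necessity.}
Let $u$ be a polynomial multiple of $f$ with $u(0)\ne0$. It is absolutely
continuous on $\T$ and vanishes on $E$. If $I$ meets $E$, the Cauchy--Schwarz
inequality gives $A_I(u)\lesssim|I|\int_I|u'|^2dm$. Therefore
\[
 \sum_In_I^{E,k}|I|^\alpha A_I(u)\lesssim2^{-k}\|u'\|_{H^2}^2.
\]
Apply Proposition~\ref{prop:upper} to $u$, with $\Theta=1$ and $v=n^{E,k}$, and
let $k\to\infty$. We obtain
\[
 \kappa_\alpha^*(E)\lesssim D_\alpha(u)/|u(0)|^2.
\]
If $f$ is cyclic, letting $u\to1$ in $\Dir_\alpha$ gives
$\kappa_\alpha^*(E)=0$.

\medskip\noindent\textbf{Sufficiency.}
Fix $k$ with $\kappa_\alpha(n^{E,k})\le1$, and let $g$ be given by
Proposition~\ref{prop:construction} for the data $(n^{E,k},0)$. If $J$ does not
meet $E$, then $a_J=0$. If $J$ meets $E$ and $|J|\le2^{-k}$, then $a_J=1$.
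Hence $q_J\le e^{k-j}$ for every arc $J$ of generation $j$ that meets $E$. By
\eqref{eq:pointwise}, $|g'|\lesssim\sum_{j\ge0}e^{k-j}2^j<\infty$ in $\D$, and
by part~(a) of the proposition, $g$ vanishes on $E$.
Theorem~\ref{thm:Korenblum} shows that $g\in[f]$. Since
$\|g-1\|_\alpha^2\lesssim\kappa_\alpha(n^{E,k})$, which tends to zero as
$k\to\infty$, the function $f$ is cyclic.
\end{proof}

\subsection{The Brown--Shields conjecture}

\begin{proof}[Proof of Theorem~\ref{thm:BS}]
Put $m_0=0$. Given $m_{k-1}$, choose an integer $s_k\ge1$ so large that
\begin{equation}\label{eq:sk}
 2^{m_{k-1}}\Bigl(h(2\pi2^{-s_k})+\frac1{s_k}\Bigr)\le\frac1k,
\end{equation}
and set $L_k=k2^{s_k}$ and $m_k=m_{k-1}+s_k+L_k$. Call an index $j\ge1$
\emph{frozen} if $m_{k-1}<j\le m_{k-1}+s_k$ for some $k$, and \emph{free}
otherwise. Consider the compact set
\[
 E=\Bigl\{\exp\Bigl(2\pi i\sum_{j\ge1}\varepsilon_j2^{-j}\Bigr):
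 \varepsilon_j\in\{0,1\},\ \varepsilon_j=0\text{ for every frozen }j\Bigr\},
\]
and let $\mathcal E_j$ be the family of arcs of generation $j$ that meet $E$.
An arc in $\mathcal E_{j-1}$ has both halves in $\mathcal E_j$ if $j$ is free,
and exactly one if $j$ is frozen.

\medskip\noindent\textbf{The set $E$ is small.}
The family $\mathcal E_{m_{k-1}+s_k}$ covers $E$ by at most $2^{m_{k-1}}$ arcs
with $|I|\le2^{-s_k}$. By \eqref{eq:sk}, the Hausdorff measure of $E$ vanishes
both for the gauge $h$ and for the gauge $1/\log(1/t)$. The latter implies that
$E$ has logarithmic capacity zero.

\medskip\noindent\textbf{The set $E$ is a Carleson set.}
Let $\ell_j=\sum_{I\in\mathcal E_j}|I|$. This number is halved at frozen
indices and unchanged at free ones. Hence $\ell_{m_{k-1}}\le2^{1-k}$, and
\[
 \sum_{m_{k-1}<j\le m_k}\ell_j\le\ell_{m_{k-1}}\bigl(1+L_k2^{-s_k}\bigr)
 \le2^{1-k}(1+k).
\]
Thus $\sum_j\ell_j<\infty$. Since
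$m\{\xi:\dist(\xi,E)<2^{-j}\}\le3\ell_j$, the function $\log\dist(\cdot,E)$ is
integrable. By Theorem~\ref{thm:TW}, $E$ is the zero set of an outer function
$f\in C^\infty(\overline\D)$.

\medskip\noindent\textbf{The function $f$ is not cyclic.}
Fix $0\le\alpha<1$ and an integer $k_0\ge1/(2c_0)$. We claim that
$\kappa_\alpha(n^{E,N})\ge2^{-m_{k_0}}$ for every $N$. We may assume that the
left-hand side is finite. Let $(x_I)$ be the corresponding solution of
\eqref{eq:solution}. Since $x_I\ge n_I^{E,N}$, the statement
\begin{equation}\label{eq:induction}
 x_I\ge1\quad\text{for every }I\in\mathcal E_{m_k}
\end{equation}
holds for all large $k$.

Suppose that \eqref{eq:induction} holds for some $k>k_0$. If both halves of an
arc $I$ carry values at least $t\ge1$, then $x_I\ge2\Phi(t)\ge t+2c_0$ by
\eqref{eq:Phi1}. Passing through the $L_k$ free indices, we get
$x_I\ge2c_0L_k$ on $\mathcal E_{m_{k-1}+s_k}$. At each of the $s_k$ frozen
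indices we lose at most a factor $2$, because $\Phi(x)\ge x/2$. Therefore
\[
 x_I\ge2c_0L_k2^{-s_k}=2c_0k\ge1,\qquad I\in\mathcal E_{m_{k-1}},
\]
which is \eqref{eq:induction} for $k-1$. By descending induction,
\eqref{eq:induction} holds for $k_0$, and so $x_\T\ge2^{-m_{k_0}}$, as claimed.

Thus $\kappa_\alpha^*(E)>0$. By the necessity part of
Theorem~\ref{thm:cyclic}(b), $f$ is not cyclic in $\Dir_\alpha$.
\end{proof}

\end{document}
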